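\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{\sc Proper holomorphic fibrations\\ of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\R^{2n}$ has a complex structure admitting a proper holomorphic
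map onto a space of smaller dimension if and only if $n\geq3$. The base can be
$\C^m$ for any $m$ with $n/2<m<n$, and the general fibre is then a Jacobian.
In particular, $\R^6$ is the total space of a proper elliptic fibration
over $\C^2$.
\end{abstract}

\noindent{\small 2020 \textit{Mathematics Subject Classification.}
Primary: 32Q55. Secondary: 14H40, 32E05.}

\section*{Introduction}

Our aim is to decide when Euclidean space, with a suitable complex structure,
is fibred by compact analytic subvarieties. By a {\em proper fibration} of a
connected complex manifold $X$ we mean a proper holomorphic map of $X$ onto a
reduced complex space of smaller dimension. Singular fibres are allowed. For
example, a holomorphically convex manifold is properly fibred by its Remmert
reduction, unless that reduction is bimeromorphic.

Two classical facts work against such a map when $X$ is contractible. First, a
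compact subvariety of a K\"ahler manifold is never homologous to zero, so $X$
cannot be K\"ahler. Second, A.~Borel and J.-P.~Serre \cite{bs}, answering a
question of D.~Montgomery and H.~Samelson, showed that Euclidean space is not a
fibre bundle with compact fibre other than a point. So the map must have
singular fibres.

The problem we study is the following: for which $n$ does $\R^{2n}$ carry a
complex structure with a proper fibration, and how large can the fibres be? It
is the holomorphic form, with singular fibres allowed, of the question of
Montgomery and Samelson. We have not seen it stated in this form in print, and
we know of no earlier example in any dimension.

The closest constructions give maps with some compact and some noncompact
fibres. E.~Calabi and B.~Eckmann \cite{ce} found complex structures on
$\R^{2n}$, $n\geq3$, that contain elliptic curves. They are open cells in
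products of two odd spheres, and they inherit a map to a product of projective
spaces. A.~Di~Scala, N.~Kasuya and D.~Zuddas \cite{dkz} settled the case of
$\R^4$, with a map onto $\PP^1$ whose fibres include both elliptic curves and
annuli. These maps are not proper, and these manifolds have no nonconstant
holomorphic functions. In the compact case, the complex structure on $S^6$
attributed to L.~Alp\"oge and Claude is fibred by $2$-tori over $\PP^1$; see
P.~Engel's account \cite{engel}. On the other hand, N.~Honda and J.~Viaclovsky
\cite{hv} proved that no complex structure on $S^6$ admits a holomorphic map
onto a surface. We shall see that $\R^6$ behaves in the opposite way: it is
never properly fibred over a curve, but it is properly fibred over $\C^2$.

Let us describe this example. Over the plane with coordinates $(u,v)$ consider
the projective cubics
\begin{equation}\label{cubics}
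y^2=x^3+ux+1-v^2.
\end{equation}
Cover the plane by the sets $\re v>-1$ and $\re v<1$. On their intersection the
family has the section $P=(0,\sqrt{1-v^2})$. Separate the two halves of the
family and glue them back by means of the translation by $P$. The resulting
threefold is diffeomorphic to $\R^6$.

Regluing a family of elliptic curves by translations goes back to K.~Kodaira
\cite{kodaira}; over bases of higher dimension it was studied by N.~Nakayama
\cite{nakayama}. It is known that it can make the class of the fibre vanish.
What has to be found is a family in which it removes all of the integral
homology. We use compactified Jacobians of hyperelliptic curves of genus $g$
over $\C^{g+1}$. In the coordinates of Jacobi and Mumford \cite{mumford}, their
theta strata are very simple. Each half of the family has a single cohomology
generator in each of the degrees $2,4,\dots,2g$, and the overlap has two. These
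two are the class of a theta locus and the class of its translate by $P$. Hence
after regluing everything cancels in the Mayer--Vietoris sequence.

We obtain in this way a proper fibration $\R^{2n}\to\C^m$ whenever $n/2<m<n$
(Theorem~\ref{existence}). We also show that the base of a proper fibration of
a contractible manifold has dimension at least $2$ (Theorem~\ref{obstruction}).
So the first part of the problem has a complete answer: exactly the dimensions
$n\geq3$ occur. Our answer to the second part is incomplete, since we do not
decide whether a base of dimension $2\leq m\leq n/2$ is possible.

\section{Sheaves and cells}

This section collects the tools that we use. Homology and cohomology have
integer coefficients unless we say otherwise.

\subsection{Compactified Jacobians}

Let $\CC\to B$ be a flat projective family of integral curves of arithmetic
genus $g$ over a complex algebraic variety. Assume that each fibre embeds in a
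smooth surface. Let $\CC^{\rm sm}$ be the locus of smooth points of the fibres,
and let $\infty\colon B\to\CC^{\rm sm}$ be a section. The next statement is due
to A.~Altman, A.~Iarrobino and S.~Kleiman.

\begin{thm}[Compactified Jacobian \cite{aik,ak}]\label{jacobian}
There is a projective $B$-scheme $Y$ with the following property. For each
$B$-scheme $T$, the $T$-points of $Y$ are the $T$-flat coherent sheaves on
$\CC\times_BT$ whose fibres are torsion free of rank one with Euler
characteristic $1-g$, modulo line bundles pulled back from $T$. The morphism
$Y\to B$ is flat, with integral fibres of dimension $g$. Over the locus of
smooth curves it is the smooth family of their Jacobians.
\end{thm}

The rules $(p,\FF)\mapsto\FF(\infty-p)$ and $(p,\FF)\mapsto\FF(p-\infty)$
define morphisms $\CC^{\rm sm}\times_BY\to Y$. For fixed $p$ they are inverse
to each other. This justifies the following definition.

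\begin{defn}[Translation]\label{translation}
Let $P$ be a holomorphic section of $\CC^{\rm sm}$ over an open subset $\Omega$
of $B$, in the classical topology. The {\em translation} $\tau_P$ is the
biholomorphism $\FF\mapsto\FF(\infty-P)$ of the part of $Y$ lying over
$\Omega$. It preserves each fibre.
\end{defn}

\subsection{Filtrations with contractible pieces}

A closed analytic subset $A$ of dimension $d$ of a complex manifold $M$ has a
fundamental class $[A]$ in the Borel--Moore group $H^{BM}_{2d}(A)$, hence in
$H^{BM}_{2d}(M)$ \cite{bh}. This class is compatible with biholomorphisms and
with restriction to open subsets. If $M$ has pure dimension $n$, Poincar\'e
duality lets us view $[A]$ in $H^{2n-2d}(M)$.

\begin{lemma}\label{cells}
Let $\emptyset=F_{-1}\subset F_0\subset\dots\subset F_r=M$ be closed analytic
subsets of a complex manifold of pure dimension. Suppose that
$E_i=F_i\setminus F_{i-1}$ is homeomorphic to a contractible manifold of real
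dimension $2d_i$. Let $A_i$ be a closed analytic subset of dimension $d_i$ with
$E_i\subset A_i\subset F_i$. Then $[A_0],\dots,[A_r]$ is a basis of $H^*(M)$.
\end{lemma}

\begin{proof}
By Poincar\'e duality, $H^{BM}_*(E_i)$ is $\Z$ in degree $2d_i$ and zero in all
other degrees. The restriction of $[A_i]$ to $E_i$ generates it, as one sees in
a small ball around a smooth point of $E_i$. In the exact sequence
\[
\cdots\to H^{BM}_q(F_{i-1})\to H^{BM}_q(F_i)\to H^{BM}_q(E_i)
\to H^{BM}_{q-1}(F_{i-1})\to\cdots
\]
all groups of odd degree vanish, by induction on $i$. So the connecting maps
are zero, and $[A_0],\dots,[A_i]$ is a basis of $H^{BM}_*(F_i)$.
\end{proof}

We shall also use that the complement of a proper closed analytic subset in a
connected complex manifold $M$ is connected, and that its fundamental group
maps onto $\pi_1(M)$. Euclidean space will be recognized through the theorem of
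J.~Stallings.

\begin{thm}[Stallings \cite{stallings}]\label{stallings}
Let $M$ be a contractible smooth manifold without boundary, of real dimension
$N\geq5$. Suppose that every compact subset of $M$ lies in a compact subset
whose complement is connected and simply connected. Then $M$ is diffeomorphic
to $\R^N$.
\end{thm}

\section{The construction of the fibration}

We first build an algebraic manifold $Y$ over $\C^{g+1}$, and then reglue it to
obtain the manifold $X$.

\subsection{The family of curves $\CC$}

Fix $g\geq1$ and a monic polynomial $f^{\rm top}(x)$ of degree $2g+1$ that is
divisible by $x^{g+1}$, for instance $x^{2g+1}$. Let $B=\C^{g+1}$. For
$t=(u_1,\dots,u_g,v)\in B$ put
\begin{equation}\label{ft}
f_t(x)=f^{\rm top}(x)+u_gx^g+\dots+u_1x+1-v^2.
\end{equation}
Let $C_t$ be the curve obtained by gluing $y^2=f_t(x)$ to
$\eta^2=\xi^{2g+2}f_t(1/\xi)$ through $\xi=1/x$, $\eta=y/x^{g+1}$. These double
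covers of $\PP^1$ form a flat projective family $\CC\to B$.

Each $C_t$ lies in the total space of $\OO_{\PP^1}(g+1)$ and has arithmetic
genus $g$. It is integral, because $f_t$ has odd degree. The point $\infty$,
given by $\xi=\eta=0$, is smooth. The functions $x$ and $y$ have poles of order
$2$ and $2g+1$ there. The form $dx/y$ identifies the relative dualizing sheaf
with $\OO((2g-2)\infty)$. The curve $C_t$ is smooth when $t$ is outside the
hypersurface $\Delta\subset B$ where $f_t$ has a multiple root.

From now on $Y\to B$ denotes the compactified Jacobian of this family. By Serre
duality, each point $\FF$ of $Y$ satisfies
\begin{equation}\label{serre}
\Hom(\FF,\OO(k\infty))\simeq H^1\bigl(\FF((2g-2-k)\infty)\bigr)^*,
\end{equation}
and the sheaf on the right has Euler characteristic $g-1-k$.

\subsection{The theta strata}

A nonzero homomorphism $\FF\to\OO(k\infty)$ is injective. Its image is
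$I_D(k\infty)$, where $D$ is a subscheme of length $k$. Hence
\[
\Theta_k=\{\,\FF\in Y\mid\Hom(\FF,\OO(k\infty))\neq0\,\}
\]
is empty for $k<0$, and for $k\geq0$ it is the image of the Abel map
\[
\alpha_k\colon\Hilb^k(\CC/B)\to Y,\qquad D\mapsto I_D(k\infty).
\]
This map is proper, so $\Theta_k$ is Zariski closed. By (\ref{serre}) we have
$\Theta_g=Y$. The {\em theta strata} are the sets
\[
\Sigma_k=\Theta_k\setminus\Theta_{k-1},\qquad 0\leq k\leq g.
\]

Let $M_k\subset\Hilb^k(\CC/B)$ be the open subscheme of those $D$ that avoid
$\infty$ and for which $1,x,\dots,x^{k-1}$ is a basis of $\OO_D$. Expressing
$x^k$ and $y$ in this basis, we see that the ideal of such a $D$ is
$(U(x),\,y-V(x))$ for unique polynomials $U$ and $V$, with $U$ monic of degree
$k$ and $\deg V<k$. The only condition on them is that $U$ divide $f_t-V^2$.
The same holds in families. So $M_k$ is the scheme of solutions $(t,U,V,W)$ of
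\begin{equation}\label{uvw}
f_t=V^2+UW,
\end{equation}
where $U,V$ are as above and $W$ is monic of degree $2g+1-k$.

For smooth curves the next statement is in \cite[Chapter IIIa]{mumford}; for
the open stratum see also A.~Beauville \cite{beauville}. We need it for
singular curves and in families, so we give the proof.

\begin{prop}[Jacobi--Mumford coordinates]\label{mumford}
For $0\leq k\leq g$ we have $\alpha_k^{-1}(\Sigma_k)=M_k$, and
$\alpha_k\colon M_k\to\Sigma_k$ is a homeomorphism. For $k=g$ it is an
isomorphism onto the open subscheme $\Sigma_g$ of $Y$.
\end{prop}

\begin{proof}
Let $\FF\in\Sigma_k$ lie over $t$, and put $A=\C[x,y]/(y^2-f_t)$. A
homomorphism $\FF\to\OO(k\infty)$ that vanishes at $\infty$ takes values in
$\OO((k-1)\infty)$, so it is zero. As $\FF$ is invertible at $\infty$, the
space of homomorphisms has dimension one. Thus $\FF=\alpha_k(D)$ for exactly
one $D$, and $D$ avoids $\infty$.

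Suppose that $\C[x]\to\OO_D$ is not onto. By Nakayama's lemma there is $a\in\C$
such that $\OO_D/(x-a)$ is not spanned by $1$. This algebra is a quotient of
$A/(x-a)$, which has dimension $2$, so the two coincide. Hence the ideal of $D$
is contained in $(x-a)$. Division by $x-a$ then gives a nonzero homomorphism
$\FF\to\OO((k-2)\infty)$, a contradiction. Therefore $D\in M_k$.

Conversely, let $D\in M_k$ have ideal $(U,y-V)$. A homomorphism from
$I_D(k\infty)$ to $\OO((k-1)\infty)$ is a rational function $h$ that vanishes
at $\infty$ and satisfies $hU\in A$ and $h(y-V)\in A$. Write $hU=p+qy$ with
$p,q\in\C[x]$. The coefficient of $y$ in $h(y-V)$ is $r=(p-qV)/U$, so $r$ is a
polynomial, and
\[
h=r+q\,\frac{y+V}{U}.
\]
If $r\neq0$, the first term has even pole order $2\deg r\geq0$ at $\infty$. If
$q\neq0$, the second has odd pole order $2\deg q+2g+1-2k>0$. The two cannot
cancel, so $h=0$. Thus $\alpha_k(D)\in\Sigma_k$.

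We have shown that $\alpha_k^{-1}(\Sigma_k)=M_k$ and that $M_k\to\Sigma_k$ is
bijective. This map is proper, being the restriction of a proper map to a full
preimage. So it is a homeomorphism.

For $k=g$ we construct the inverse morphism. Let $\FF$ be a $T$-point of
$\Sigma_g$, and let $\rho\colon\CC\times_BT\to T$ be the projection. By
(\ref{serre}), on each fibre $\FF((g-1)\infty)$ has $h^0=h^1=0$. Hence
$\mathcal{G}=\FF((g-2)\infty)$ has $h^0=0$ and $h^1=1$ on each fibre. It
follows that $R^1\rho_*\mathcal{G}$ is invertible and commutes with base
change. By relative duality the same is true of its dual
$\rho_*\mathcal{H}om(\FF,\OO(g\infty))$. A local generator of this sheaf is a
homomorphism that is injective on every fibre. It is therefore injective with
$T$-flat cokernel, and it defines a flat family of subschemes of length $g$.
This family does not depend on the generator. So we get a morphism
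$T\to M_g$, and this construction is inverse to $\alpha_g$.
\end{proof}

We write $U_i,V_i,W_i$ for the coefficients of $x^i$ in $U,V,W$. The number of
parameters in (\ref{ft}) was chosen so that all the strata of positive index
are governed by the same smooth affine quadric,
\[
Q=\{\,(U_0,V_0,W_0,v)\in\C^4\mid V_0^2+U_0W_0=1-v^2\,\}.
\]

\begin{lemma}\label{quadric}
We have $M_0=B$. For $1\leq k\leq g$ there is an isomorphism
$M_k\simeq Q\times\C^{g+k-2}$ whose first component is $(U_0,V_0,W_0,v)$.
\end{lemma}

\begin{proof}
The first claim is clear. Let $k\geq1$ and compare the coefficients of $x^j$ in
(\ref{uvw}). For $g+1\leq j\leq2g$ the left side is a constant. The right side
is $W_{j-k}$ plus a polynomial in the coefficients of $U$ and $V$ and in the
$W_i$ with $i>j-k$. These equations express $W_{2g-k},\dots,W_{g+1-k}$, in this
order, as polynomials in the coefficients of $U$ and $V$. For $1\leq j\leq g$
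the equation determines $u_j$. The variables that remain are
\[
U_0,\dots,U_{k-1},\quad V_0,\dots,V_{k-1},\quad W_0,\dots,W_{g-k},\quad v.
\]
The only equation that remains is the one with $j=0$, which defines $Q$.
\end{proof}

\subsection{The manifold $Y$}

\begin{prop}\label{smooth}
The space $Y$ is a complex manifold of pure dimension $2g+1$, and $\Theta_k$
has dimension $g+k+1$ for $0\leq k\leq g$.
\end{prop}

\begin{proof}
By Proposition~\ref{mumford} and Lemma~\ref{quadric}, the stratum $\Sigma_k$
has dimension $g+k+1$, and $Y$ is smooth along $\Sigma_g$. It is enough to move
an arbitrary point $\FF$, lying over $t$, into $\Sigma_g$ by translations.

Choose $N\geq g$ with $H^1(\FF(N\infty))=0$, so that
$h^0(\FF(N\infty))=\ell=N+1-g$. A nonzero section of a torsion free sheaf does
not vanish at a general point. So we can choose, one after another, smooth
points $p_1,\dots,p_\ell$ of $C_t$ such that $\FF(N\infty-\sum p_i)$ has no
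sections. Its Euler characteristic is zero, so its $H^1$ vanishes too. By
(\ref{serre}) with $k=g-1$, the sheaf $\FF(\ell\infty-\sum p_i)$ lies in
$\Sigma_g$. Extend the $p_i$ to holomorphic sections $P_i$ of $\CC^{\rm sm}$
near $t$. Then $\tau_{P_1}\circ\dots\circ\tau_{P_\ell}$ maps a neighborhood of
$\FF$ biholomorphically onto an open subset of $\Sigma_g$.
\end{proof}

\subsection{The regluing by the section $P$}

Consider the open subsets of $B$
\[
B_+=\{\re v>-1\},\qquad B_-=\{\re v<1\},\qquad B_0=B_+\cap B_-.
\]
We denote by $Y_+,Y_-,Y_0$ their preimages in $Y$, and by $Q_+,Q_-,Q_0$ the
subsets of $Q$ defined by the same inequalities. On the strip
$S=\{|\re v|<1\}$ the function $1-v^2$ has a holomorphic square root $s(v)$,
which has no zeros. So
\[
P(t)=(0,s(v))\in C_t
\]
is a holomorphic section of $\CC^{\rm sm}$ over $B_0$. Let
$\tau=\tau_P\colon Y_0\to Y_0$.

\begin{defn}\label{defx}
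The space $X$ is obtained from the disjoint union of $Y_+$ and $Y_-$ by
identifying each $\FF\in Y_0\subset Y_-$ with $\tau(\FF)\in Y_0\subset Y_+$. We
denote by $\pi\colon X\to B$ the map induced by the two projections.
\end{defn}

Two points of $X$ either have different images in $B$ or lie together in one of
the two charts. So $X$ is Hausdorff, and it is a complex manifold of dimension
$2g+1$. Over each of $B_+$ and $B_-$, the map $\pi$ is isomorphic to the
projection of $Y$. Hence $\pi$ is proper, flat and surjective, with irreducible
projective fibres of dimension $g$, and it is a submersion over
$B\setminus\Delta$. The trivial sheaf gives a section over $B_+$ and a section
over $B_-$.

\begin{example}
For $g=1$ and $f^{\rm top}=x^3$, the Abel map $\alpha_1$ identifies $Y$ with
the family of cubics (\ref{cubics}). The stratum $\Sigma_0$ is the section at
infinity. The stratum $\Sigma_1$ is the affine part, which becomes the quadric
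$Q$ under $U_0=-x$, $V_0=y$, $W_0=x^2+u$.
\end{example}

\section{The structure of the manifold $X$}

\subsection{The decomposition of the two charts and of their overlap}

Let $L=\{U_0=0,\ V_0=s(v)\}\subset Q_0$.

\begin{lemma}\label{pieces}
The manifolds $Q_+$, $Q_-$, $L$ and $Q_0\setminus L$ are contractible.
\end{lemma}

\begin{proof}
Write $z=(U_0,V_0,W_0)$ and $q(z)=V_0^2+U_0W_0$. On $Q_\pm$ the function
$1\pm v$ has positive real part, so we can set $z'=z/\sqrt{1\pm v}$. The
equation of $Q$ becomes $q(z')=1\mp v$. Hence $z'$ maps $Q_\pm$
biholomorphically onto $\{z'\in\C^3\mid\re q(z')<2\}$, which is star-shaped.

Dividing $z$ by $s(v)$ identifies $Q_0$ with $S\times\{q=1\}$. It identifies
$L$ with the product of $S$ and the line $\{U_0=0,\ V_0=1\}$. On the complement
of this line in the surface $\{q=1\}$ the function
\[
\lambda=\frac{1+V_0}{U_0}=\frac{W_0}{1-V_0}
\]
is regular. The pair $(U_0,\lambda)$ maps this complement isomorphically onto
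$\C^2$, with inverse $V_0=\lambda U_0-1$, $W_0=\lambda(2-\lambda U_0)$. So
$L\simeq S\times\C$ and $Q_0\setminus L\simeq S\times\C^2$.
\end{proof}

We write $\Theta_k^\pm=\Theta_k\cap Y_\pm$ and $\Theta_k^0=\Theta_k\cap Y_0$,
and similarly for the strata. The next proposition is the main step.

\begin{prop}[Cohomology of the charts]\label{charts}
The manifolds $Y_+$, $Y_-$ and $Y_0$ are connected, and their cohomology
vanishes outside the degrees $0,2,\dots,2g$. For $1\leq j\leq g$,
\[
H^{2j}(Y_\pm)=\Z\,[\Theta^\pm_{g-j}],\qquad
H^{2j}(Y_0)=\Z\,[\Theta^0_{g-j}]\oplus\Z\,[\tau(\Theta^0_{g-j})].
\]
\end{prop}

\begin{proof}
By Proposition~\ref{mumford} and Lemma~\ref{quadric}, the stratum
$\Sigma_k^\pm$ is homeomorphic to $B_\pm$ if $k=0$, and to
$Q_\pm\times\C^{g+k-2}$ if $k\geq1$. These manifolds are contractible.
Lemma~\ref{cells}, with $F_k=A_k=\Theta_k^\pm$, gives the result for $Y_\pm$.

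We turn to $Y_0$. Let $1\leq k\leq g$. If $D$ has length $k-1$, then
\[
\tau\bigl(I_D((k-1)\infty)\bigr)=(I_PI_D)(k\infty).
\]
Since $I_P$ is invertible, the ideals $I_PI_D$ are exactly the ideals of the
subschemes of length $k$ that contain $P$. So $\tau(\Theta^0_{k-1})$ is the
image of these subschemes under $\alpha_k$. In particular it lies in
$\Theta^0_k$. The subscheme with ideal $(U,y-V)$ contains $P$ if and only if
$U_0=0$ and $V_0=s(v)$. By Proposition~\ref{mumford}, the set
\[
Z_k=\tau(\Theta^0_{k-1})\cap\Sigma_k^0
\]
therefore corresponds to $L\times\C^{g+k-2}$ under the homeomorphism
$\Sigma_k^0\simeq Q_0\times\C^{g+k-2}$.

Now refine the theta filtration of $Y_0$ by inserting, for each $k\geq1$, the
closed analytic set
\[
\Theta^0_{k-1}\cup\tau(\Theta^0_{k-1})=\Theta^0_{k-1}\cup Z_k
\]
between $\Theta^0_{k-1}$ and $\Theta^0_k$. The pieces of the new filtration are
$\Sigma_0^0\simeq B_0$, the sets $Z_k$, of dimension $g+k$, and the sets
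$\Sigma_k^0\setminus Z_k$, of dimension $g+k+1$. By Lemma~\ref{pieces} they are
all homeomorphic to contractible manifolds. Apply Lemma~\ref{cells}, using
$\tau(\Theta^0_{k-1})$ for the piece $Z_k$ and the sets $\Theta^0_k$ for the
others. We find that the classes
\[
[\Theta^0_k]\quad(0\leq k\leq g),\qquad
[\tau(\Theta^0_k)]\quad(0\leq k\leq g-1)
\]
form a basis of $H^*(Y_0)$. Those with index $k$ have degree $2(g-k)$.
\end{proof}

\subsection{The homotopy type}

\begin{prop}\label{contractible}
The manifold $X$ is contractible.
\end{prop}

\begin{proof}
Identify the intersection of the two charts of $X$ with $Y_0\subset Y_+$. By
Definition~\ref{defx}, the set $\Theta_k^+$ meets this intersection in
$\Theta_k^0$, while $\Theta_k^-$ meets it in $\tau(\Theta_k^0)$. By
Proposition~\ref{charts}, the difference of the restriction maps
\begin{equation}\label{mv}
H^q(Y_+)\oplus H^q(Y_-)\longrightarrow H^q(Y_0)
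\end{equation}
is therefore an isomorphism for every $q>0$. It is onto for $q=0$. The
Mayer--Vietoris sequence gives $H^0(X)=\Z$ and $H^q(X)=0$ for $q>0$. By the
universal coefficient theorem, $X$ has the homology of a point.

The stratum $\Sigma_g^\pm$ is contractible, and it is the complement of a
proper analytic subset of the connected manifold $Y_\pm$. So $Y_+$ and $Y_-$
are simply connected. Since $Y_0$ is connected, $X$ is simply connected by van
Kampen's theorem. The theorems of Hurewicz and Whitehead finish the proof.
\end{proof}

\begin{remark}
For the algebraic manifold $Y$, both generators on the left of (\ref{mv})
restrict to $[\Theta^0_{g-j}]$ when $q=2j$. Hence
$H^{2j}(Y)\simeq H^{2j+1}(Y)\simeq\Z$ for $1\leq j\leq g$. The regluing cancels
these $2g$ groups in pairs.
\end{remark}

\subsection{The topology at infinity}

For $R>1$ let $\Omega\subset B$ be the complement of the closed ball of radius
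$R$ about the origin, and let $X_\Omega=\pi^{-1}(\Omega)$. The following
argument is of the same kind as M.~Nori's \cite[Lemma 1.5]{nori}.

\begin{prop}\label{end}
The manifold $X_\Omega$ is connected and simply connected.
\end{prop}

\begin{proof}
Let $\Omega'=\Omega\setminus\Delta$ and $X'=\pi^{-1}(\Omega')$. The map
$X'\to\Omega'$ is a proper submersion, hence a fibre bundle, with connected
base and connected fibre. So $X'$ is connected. It is the complement of a
nowhere dense analytic subset of $X_\Omega$. Hence $X_\Omega$ is connected, and
$\pi_1(X')\to\pi_1(X_\Omega)$ is onto.

Choose a point of $\Omega'$ whose last coordinate $v_0$ satisfies
$\re v_0>R$, and let $F$ be the fibre over it. The hyperplane $v=v_0$ lies in
$\Omega\cap B_+$, so we may work in the chart $Y_+$. The set $F\cap\Sigma_g$ is
the complement of a theta divisor in the Jacobian $F$, so its fundamental group
maps onto $\pi_1(F)$. It is contained in $\Sigma_g\cap\{v=v_0\}$, which is a
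subset of $X_\Omega$. By Lemma~\ref{quadric}, this subset is the product of
$\C^{2g-2}$ and the smooth affine quadric surface $V_0^2+U_0W_0=1-v_0^2$. It
has the homotopy type of $S^2$. Therefore $\pi_1(F)$ has trivial image in
$\pi_1(X_\Omega)$.

The homotopy sequence of the bundle now gives a surjection
\[
\pi_1(\Omega')\longrightarrow\pi_1(X_\Omega).
\]
Since $\dim B\geq2$, the set $\Omega$ is simply connected. So $\pi_1(\Omega')$
is normally generated by the boundaries of small discs in $\Omega$ transverse
to $\Delta$. A local section of $\pi$ lifts each of these discs to $X_\Omega$.
Hence the surjection kills all these generators, and $\pi_1(X_\Omega)=1$.
\end{proof}

\subsection{The main results}

\begin{thm}[Existence of proper fibrations]\label{existence}
Let $n/2<m<n$. Then $\R^{2n}$, with its standard smooth structure, has a
complex structure that admits a proper, flat, surjective holomorphic map onto
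$\C^m$. All the fibres are irreducible projective varieties of dimension
$g=n-m$, and the general fibre is the Jacobian of a curve of genus $g$. The
Jacobian of any given hyperelliptic curve of genus $g$, or any given elliptic
curve if $g=1$, can be made to occur as a fibre.
\end{thm}

\begin{proof}
Let $X$ be the manifold of Definition~\ref{defx} for this value of $g$. It is
contractible by Proposition~\ref{contractible}, and its real dimension is
$4g+2\geq6$. Since $\pi$ is proper, the preimages of the closed balls of $B$
are compact, and each compact subset of $X$ lies in one of them. By
Proposition~\ref{end} and Theorem~\ref{stallings}, $X$ is diffeomorphic to
$\R^{4g+2}$.

The inequality $m>n/2$ says that $m\geq g+1$. So
\[
\pi\times\mathrm{id}\colon X\times\C^{m-g-1}\longrightarrow\C^m
\]
is the required map. Finally, each curve as in the statement has an equation
$y^2=f(x)$ with $f$ monic of degree $2g+1$. If $f^{\rm top}$ is the sum of the
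terms of $f$ of degree greater than $g$, then $f=f_t$ for some $t\in B$.
\end{proof}

\begin{thm}[Restrictions on the base and on the fibres]\label{obstruction}
Let $M$ be a connected complex manifold of dimension $n$ with $H_q(M,\Q)=0$ for
all $q>0$. Let $\varphi\colon M\to T$ be a proper fibration. Then
$\dim T\geq2$. Moreover, the components of a general fibre have vanishing
rational Chern classes in all positive degrees. In particular, if they are
curves, they are elliptic.
\end{thm}

\begin{proof}
The manifold $M$ is not compact, since $H_{2n}(M,\Q)=0$. So $T$ is not compact
either, and $\dim T>0$. Suppose that $\dim T=1$, so that $n\geq2$. By Stein
factorization we may assume that $T$ is a connected open Riemann surface and
that the fibres are connected. The critical values form a closed discrete set.

We claim that $R^1\varphi_*\Q$ has no nonzero section with compact support. On
the set of regular values this sheaf is a local system. That set is connected
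and not relatively compact, so a section with compact support vanishes on it.
The germ of the section at a critical value $c$ is represented by a class
$a\in H^1(\varphi^{-1}(D),\Q)$, where $D$ is a small disc about $c$ containing
no other critical value. The class $a$ vanishes on the fibres over
$D^*=D\setminus\{c\}$. Over $D^*$ the map $\varphi$ is a fibre bundle with
connected fibre, so there $a=\varphi^*b$ for some $b\in H^1(D^*,\Q)$.

Take a small holomorphic disc in $\varphi^{-1}(D)$ that meets $\varphi^{-1}(c)$
only at its centre. Then $a$ vanishes on its boundary, while the image of the
boundary winds a positive number of times around $c$. Hence $b=0$. Restriction
from $\varphi^{-1}(D)$ to $\varphi^{-1}(D^*)$ is injective on $H^1$, so $a=0$.
This proves the claim.

The Leray spectral sequence with compact supports gives an exact sequence
\[
0=H^0_c(T,R^1\varphi_*\Q)\longrightarrow H^2_c(T,\Q)\longrightarrow
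H^2_c(M,\Q)\simeq H_{2n-2}(M,\Q).
\]
The middle group is $\Q$ and the last one is zero, a contradiction. So
$\dim T\geq2$.

A component $F$ of a general fibre is a submanifold with trivial normal bundle.
Its Chern classes are thus restrictions of those of $M$, which vanish
rationally.
\end{proof}

\begin{cor}
For $n\geq1$, the space $\R^{2n}$ has a complex structure with a proper
fibration if and only if $n\geq3$. For $n=3$ the base is necessarily a surface,
and the components of the general fibre are elliptic curves.
\end{cor}

\begin{proof}
For $n\geq3$ take $m=n-1$ in Theorem~\ref{existence}. The rest follows from
Theorem~\ref{obstruction}.
\end{proof}

\begin{cor}
The manifolds of Theorem~\ref{existence} are holomorphically convex, and a
compact curve passes through each of their points. No symplectic form tames
their complex structure, and no closed analytic hypersurface maps onto the
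base.
\end{cor}

\begin{proof}
A manifold with a proper holomorphic map to $\C^m$ is holomorphically convex.
The fibres are projective varieties of positive dimension, so they are covered
by compact curves. A taming symplectic form would have positive integral on
such a curve, although it is exact. A hypersurface mapping onto $\C^m$ would
cut a nonzero effective divisor on some smooth fibre. Its cohomology class
would then be nonzero, although $H^2(\R^{2n})=0$.
\end{proof}

\begin{remark}
Fibres that are homologous to zero are familiar from the Hopf surfaces and from
the manifolds of \cite{ce}. There the fibration is a principal torus bundle, so
the total space has Euler characteristic zero. Calabi and Eckmann reach a cell
by removing a closed subset, and this is where properness is lost. Here nothing
is removed. The Euler characteristic of $X$ comes from the singular fibres.
\end{remark}

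\begin{remark}
The inequality $m>n/2$ enters through Lemma~\ref{quadric}. With one parameter
fewer in (\ref{ft}), the coefficient $W_0$ would no longer be a free coordinate
on the open stratum. We do not know whether the inequality is necessary. The
first case that Theorems~\ref{existence} and~\ref{obstruction} leave open is
that of a proper fibration of $\R^8$ over a surface.
\end{remark}

\end{document}
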